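\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Proper self-maps of convex domains]{Proper holomorphic self-maps of a convex domain with $C^2$ boundary}
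\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^n$, $n\geqslant 2$, be a bounded convex domain with boundary of class $C^2$, and let $f\colon\Omega\to\Omega$ be a proper holomorphic map. We prove that $f$ is an automorphism. This settles the convex case of the proper self-map problem. The boundary may be of infinite type and may contain analytic discs, and $f$ is not assumed to extend to it.
\end{abstract}

\maketitle

\section{Introduction}

The unit disc has proper holomorphic self-maps of every degree, namely the finite Blaschke products. Alexander \cite{Al77} discovered that the ball of $\C^n$, $n\geqslant2$, has none other than its automorphisms. It is a long-standing problem to decide whether the same is true of every bounded domain with smooth boundary in $\C^n$; see the surveys \cite{Bed,Fo,PSS}.

The answer is positive for strictly pseudoconvex domains with $C^2$ boundary, by Pinchuk \cite{Pi}, and for pseudoconvex domains with real analytic boundary, by Bedford and Bell \cite{BB82}. Most other results concern domains with a circle action. Berteloot \cite{Ber} treated complete Reinhardt domains with $C^2$ boundary. Coupet, Pan and Sukhov \cite{CPS} treated pseudoconvex quasi-circular domains of finite type in $\C^2$, and Janardhanan \cite{Ja} treated balanced domains of finite type with a plurisubharmonic defining function. Opshtein \cite{Op06,Op10} studied the problem through the dynamics of the map. He showed, among other things, that the iterates of a non-injective proper self-map cannot approach a strictly pseudoconvex boundary point.

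The usual approach is to extend the map smoothly to the boundary and to follow the order of vanishing of the Levi determinant along orbits. This gives no control at points of infinite type, and it is unavailable when the boundary is only twice differentiable. In this paper we solve the problem for convex domains, with the same regularity as in Pinchuk's theorem.

\begin{thm}\label{thm:main}
Let $\Omega\subset\C^n$, $n\geqslant2$, be a bounded convex domain with $C^2$ boundary. Then every proper holomorphic map $f\colon\Omega\to\Omega$ is an automorphism.
\end{thm}

No symmetry of $\Omega$ is assumed. The main point of the proof is that a self-map of degree at least two would itself produce a one-parameter group of automorphisms, and would be equivariant for it.

\subsection{Proof strategy}

We deduce Theorem~\ref{thm:main} from three propositions; the notation is explained in Section~\ref{subsec:notation}. The first says that all proper self-maps are uniformly rigid at one point of $\Omega$.

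\begin{prop}\label{prop:rigid}
There exist a point $z_0\in\Omega$, a constant $c>0$ and a finite-dimensional real vector space $\mathfrak k$ of germs of holomorphic vector fields at $z_0$, such that the following hold for every proper holomorphic map $F\colon\Omega\to\Omega$.

\smallskip
(a) $|JF(z_0)|\geqslant c\,r(F(z_0))^n$.

\smallskip
(b) $F^*Y\in\mathfrak k$ for every complete holomorphic vector field $Y$ on $\Omega$.
\end{prop}

The second produces the symmetry, which we obtain by pushing the radial vector field forward under the iterates of $f$. Let $\cC$ be the set of holomorphic vector fields $X$ on $\Omega$ such that $X$ is semicomplete and $iX$ is complete.

\begin{prop}\label{prop:field}
Let $f\colon\Omega\to\Omega$ be a proper holomorphic map of degree $d\geqslant2$. There exist a non-zero $X\in\cC$ and $\lambda>1$ with the following properties.

\smallskip
(a) $Df(X)=\lambda\,X\circ f$.

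\smallskip
(b) For each $\eps>0$ there is $C_\eps$ such that
\[
\sum_{f^k(y)=z}\|D(P\circ f^k)_y\|\leqslant C_\eps\,(d\lambda)^ke^{\eps k}
\]
for all $k\geqslant2$, all geodesic pairs $(\varphi,P)$ with $\varphi(0)=0$, and all $z\in\varphi(\D)$.
\end{prop}

The third says that such a vector field is asymptotically normal to the boundary.

\begin{prop}\label{prop:normal}
Let $X\in\cC$ be non-zero. There exist $\beta\in(0,1)$ and a H\"older continuous function $a\colon\partial\Omega\to[0,\infty)$, not identically zero, such that
\[
\kappa\bigl(z;X(z)-a(q)\nu(q)\bigr)\lesssim t^{\beta-1},\qquad z=q+t\nu(q),
\]
for all $q\in\partial\Omega$ and all small $t>0$.
\end{prop}

Propositions~\ref{prop:field} and~\ref{prop:normal} allow us to move half of a suitable fibre of $f^k$, along the flow of $X$, into another fibre and to a distance at least $e^{-\eps k}$ from $\partial\Omega$. Proposition~\ref{prop:rigid}(a) and B\'ezout's theorem then show that there is no room there for so many points.

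\subsection{Notational conventions}\label{subsec:notation}

Throughout, $\Omega$ is as in Theorem~\ref{thm:main} and $0\in\Omega$. Composing the Minkowski functional with a suitable convex function gives a convex $C^2$ function $\rho\geqslant-1$ on $\C^n$, with bounded Hessian, such that $\Omega=\{\rho<0\}$ and $\nabla\rho\neq0$ on $\partial\Omega$. We put
\[
r=-\rho,\qquad \theta_z=2\,\partial\rho(z),\qquad \nu=-\nabla\rho/|\nabla\rho|^2\quad\text{near }\partial\Omega.
\]
Thus $\theta_z$ is a complex linear form, $\Re\theta_z$ is the differential of $\rho$, and $\theta_z(\nu(z))=-1$.

We write $DF$ for the derivative of $F$, $JF$ for its determinant, and $f^k$ for the $k$-th iterate of $f$. Sums over fibres are counted with multiplicity. A vector field is \emph{semicomplete} if its flow exists for all $t\geqslant0$, and \emph{complete} if it exists for all real $t$. Its pullback $F^*Y=(DF)^{-1}(Y\circ F)$ is meromorphic.

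The Kobayashi distance and metric are $K$ and $\kappa$, normalized by $\kappa(0;1)=1$ on the unit disc $\D$. A \emph{geodesic pair} consists of holomorphic maps $\varphi\colon\D\to\Omega$ and $P\colon\Omega\to\D$ with $P\circ\varphi=\id$; we then call $\varphi$ a \emph{geodesic}. The letters $c,C$ denote positive constants that may change from line to line. These constants, and those implied in $\lesssim$ and $\asymp$, never depend on $k$.

\subsection{Structure of the paper}

Section~\ref{sec:remarks} discusses the hypotheses, and Section~\ref{sec:prelim} gathers the facts about convex domains that we need. The three propositions are proved in Sections~\ref{sec:rigid}, \ref{sec:field} and~\ref{sec:normal}. They are combined in Section~\ref{sec:main}.

\section{Motivating remarks}\label{sec:remarks}

\subsection{Remarks on Theorem~\ref{thm:main}}

\begin{remark}
Convexity alone does not suffice, as the self-map $(z_1,z_2)\mapsto(z_1^2,z_2)$ of the bidisc shows.
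\end{remark}

\begin{remark}
The obstruction is a global one. For $m\geqslant2$, the unbounded pseudoconvex domain
\[
\{(z,w)\in\C^2:\ \Re w>(\log^+|z|)^{m+1}\}
\]
has $C^m$ boundary and has strictly pseudoconvex boundary points. It admits the proper self-map $(z,w)\mapsto(z^2,2^{m+1}w)$, which satisfies Proposition~\ref{prop:field}(a) with $X=\partial/\partial w$. So the existence of $X$ does not by itself lead to a contradiction.
\end{remark}

\subsection{Remarks on Proposition~\ref{prop:field}}

\begin{remark}
Our construction of $X$ also works in dimension one, but part~(a) does not. It depends on Proposition~\ref{prop:rigid}(b), which forces the spaces spanned by the successive pullbacks of $X$ to stabilize. For a general Blaschke product these pullbacks keep acquiring new poles. Pullbacks of tangent vector fields near a strictly pseudoconvex point were used by Berteloot \cite{Ber}, in a setting where the fields are supplied by a torus action.
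\end{remark}

\section{Preliminaries}\label{sec:prelim}

Let $M\subset\C^n$ be a convex domain containing no complex line. Then $K$ is complete and $\kappa(z;\cdot)$ is a norm. By the theorem of Lempert and Royden--Wong, there is a geodesic pair through any two points, and one tangent to any given non-zero vector; see \cite{Le,JP,BS}. Put
\[
I(z)=I_M(z)=\{v:\ z+\overline{\D}\,v\subset M\},
\]
and let $\|\cdot\|_z$ be the norm with this unit ball. Then $\frac12\|v\|_z\leqslant\kappa(z;v)\leqslant\|v\|_z$; see \cite[Section~2]{Zi}. By convexity, $(1-t)I(z)\subset I(w)\subset(1+t)I(z)$ if $w\in z+tI(z)$ and $t<1$. Integrating along paths, we get
\begin{equation}\label{eq:I}
I(w)\subset C_RI(z)\quad\text{and}\quad\|w-z\|_z\leqslant C_RK(z,w)\qquad\text{if }K(z,w)\leqslant R.
\end{equation}

We will also use affine rescaling \cite{Fr,Zi}. Let $M_j$ be convex domains containing a point $o$, such that the sets $I_{M_j}(o)$ lie between two fixed balls about the origin. Then a subsequence converges, in the local Hausdorff topology, to a convex domain containing no complex line, and $K$, $\kappa$ and $I$ converge locally uniformly. In particular, holomorphic maps between two such sequences which preserve base points have convergent subsequences.

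For $\Omega$ itself, comparison with supporting half-spaces and interior balls gives
\begin{gather}
K(0,z)=\tfrac12\log\bigl(1/r(z)\bigr)+O(1),\label{eq:K}\\
|v|+\frac{|\theta_z(v)|}{r(z)}\ \lesssim\ \kappa(z;v)\ \lesssim\ \frac{|v|}{\sqrt{r(z)}}+\frac{|\theta_z(v)|}{r(z)}.\label{eq:kappa}
\end{gather}
Moreover,
\begin{equation}\label{eq:grad}
\|\theta_x-\theta_z\|\lesssim e^{K(z,x)}\sqrt{r(z)}.
\end{equation}
Indeed, $u(x)=r(z)-\Re\theta_z(x-z)$ is positive and pluriharmonic on $\Omega$, so $u(x)\leqslant e^{2K(z,x)}r(z)$. The function $u+\rho$ is non-negative on $\C^n$ and has bounded Hessian, so $|\nabla(u+\rho)|^2\lesssim u+\rho\leqslant u$ on $\Omega$.

\begin{lemma}\label{lem:hopf}
If $F\colon\Omega\to\Omega$ is proper and holomorphic, then $r\circ F\asymp r$. Hence $C^{-k}r\leqslant r\circ F^k\leqslant C^kr$.
\end{lemma}

\begin{proof}
The lower bound follows from \eqref{eq:K}. The upper bound is Hopf's lemma for the negative plurisubharmonic function $w\mapsto\max_{F(y)=w}\rho(y)$.
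\end{proof}

\begin{lemma}\label{lem:lift}
Let $F\colon M_1\to M_2$ be a proper holomorphic map of degree $m$ between convex domains of $\C^n$ containing no complex line. Let $w=F(z)$ and $0<t<1$, and let $U$ be the component of $F^{-1}(w+tI(w))$ containing $z$. Then $F$ maps $U$ properly onto $w+tI(w)$, and
\[
\tanh K(z,z')\leqslant 8m\,t^{1/m}\qquad\text{for all }z'\in U.
\]
\end{lemma}

\begin{proof}
The first assertion holds because $F$ is proper and open. Let $P\colon M_1\to\D$ be holomorphic with $P(z)=0$, and put $Q_x(T)=\prod_{F(y)=x}(T-P(y))$. For $|T|\leqslant1$ and $x\in w+tI(w)$, the Schwarz lemma gives $|Q_x(T)-Q_w(T)|\leqslant2^{m+1}t$. So each root of $Q_x$ is within $4t^{1/m}$ of a root of $Q_w$. Since $P(U)$ is connected and contains $0$, we have $|P|\leqslant8mt^{1/m}$ on $U$. Now take $P$ from a geodesic pair through $z$ and $z'$.
\end{proof}

Call a holomorphic vector field $A$ on $\D$ \emph{dissipative} if, for all $\zeta\ne\zeta'$, the function $K(\zeta+tA(\zeta),\zeta'+tA(\zeta'))$ has non-positive derivative at $t=0$. Statements like the next one are familiar in the theory of semigroups \cite{BP,BCD}.

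\begin{lemma}\label{lem:semi}
(a) For a holomorphic vector field $Y$ on a bounded convex domain, the following are equivalent:
\begin{itemize}
\item[(i)] $Y$ is semicomplete;
\item[(ii)] there are holomorphic self-maps $\Psi_t=\id+tY+o(t)$, $t\geqslant0$;
\item[(iii)] $DP(Y\circ\varphi)$ is dissipative for every geodesic pair $(\varphi,P)$.
\end{itemize}
In particular, the semicomplete fields form a closed convex cone.

\smallskip
(b) A family of semicomplete fields which is bounded on some ball is bounded on every compact set.
\end{lemma}

\begin{proof}
(a) Clearly (i) implies (ii), and (ii) implies (iii) by the Schwarz--Pick lemma for $P\circ\Psi_t\circ\varphi$. Assume (iii), and let $\Phi_t$ be the local flow. The function $K(\Phi_tz,\Phi_tz')$ is locally Lipschitz in $t$. At each time it is touched from below by a function $K(P\Phi_tz,P\Phi_tz')$ whose derivative at that time is non-positive. So it is non-increasing. Taking $z'=\Phi_sz$ with $s$ small, we see that each trajectory has bounded Kobayashi speed. This gives (i).

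(b) By homogeneity it suffices to show that if $Y_j\to0$ on a ball, then $Y_j\to0$ locally uniformly. The flows $\Phi^j_t$ tend to the identity on a smaller ball, uniformly for $t\in[0,1]$. By Montel's theorem they do so on every compact set. Now use the identity $\Phi^j_1-\id=\bigl(\int_0^1D\Phi^j_t\,dt\bigr)Y_j$.
\end{proof}

The last lemma is a case of results of Bedford and Bell \cite{BB85}. We recall how it follows from Bell's Bergman kernel method.

\begin{lemma}\label{lem:ball}
Let $F_1,F_2\colon\B\to M$ be proper holomorphic maps from the ball onto a domain of $\C^n$, $n\geqslant2$. Then every biholomorphic germ $\gamma$ with $F_2\circ\gamma=F_1$ extends to an automorphism of $\B$.
\end{lemma}

\begin{proof}
Let $\gamma_j$ be the local branches of $F_2^{-1}\circ F_1$. Identify the Bergman space with the space of square-integrable holomorphic $n$-forms. The operator $T=F_1^*(F_2)_*$ is bounded, its adjoint is $F_2^*(F_1)_*$, and $Th=\sum_jJ\gamma_j\cdot h\circ\gamma_j$.

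Let $h$ be a polynomial. Then $\langle g,Th\rangle=\langle T^*g,h\rangle$ depends only on a finite jet of $T^*g$ at $0$, and hence only on a finite jet of $g$ along the finite set $F_1^{-1}(F_2(0))$. So $Th$ is a finite combination of derivatives of the Bergman kernel, and is rational. Taking for $h$ the powers of a general linear form $\ell$ and solving the resulting Hankel system, we find that the symmetric functions of the $\ell\circ\gamma_j$ are rational.

Thus $\gamma$ is algebraic, and it continues holomorphically across a general point of the sphere. By properness it maps the sphere into itself near that point. By Alexander's theorem \cite{Al74}, a non-constant germ with this property extends to an automorphism.
\end{proof}

\section{Proof of Proposition~\ref{prop:rigid}}\label{sec:rigid}

Let $S\subset\partial\Omega$ be the set where the Hessian of $\rho$ is positive definite on the real tangent space. It is open, and it contains every point of $\partial\Omega$ farthest from $0$. For $z$ near a compact subset of $S$ we have
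\begin{equation}\label{eq:strong}
\operatorname{diam}I(z)\lesssim\sqrt{r(z)},\qquad\vol I(z)\lesssim r(z)^{n+1}.
\end{equation}
We use Pinchuk's scaling at points of $S$. Given $z_j\to p\in S$, put $r_j=r(z_j)$ and
\[
A_j(z)=\bigl(r_j^{-1/2}\pi_j(z-z_j),\ 1-r_j^{-1}\theta_{z_j}(z-z_j)\bigr),
\]
where $\pi_j$ is the orthogonal projection to $\ker\theta_{z_j}\simeq\C^{n-1}$. Along a subsequence, $r_j^{-1}r\circ A_j^{-1}$ converges locally uniformly to
\[
h(w',w_n)=\Re w_n-Q(w'),
\]
where $Q$ is a positive definite real quadratic form. Thus $A_j\Omega\to\bS=\{h>0\}$, and $A_jz_j=(0,1)$. Subtracting a holomorphic quadratic form from $w_n$ replaces $Q$ by its Hermitian part $H$. This identifies $\bS$ with the Siegel model of the ball.

\subsection{Key lemma}

For smooth strictly pseudoconvex domains, the absence of branching is due to Diederich and Forn\ae ss \cite{DF}. We need a local version for $C^2$ boundaries.

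\begin{lemma}\label{lem:unbranched}
If $F\colon\Omega\to\Omega$ is proper and holomorphic, then the closure of $V=\{JF=0\}$ does not meet $S$.
\end{lemma}

\begin{proof}
Fix $p\in S$ and put $\Theta(z)=\vol I(F(z))/\vol I(z)$. By \eqref{eq:kappa}, \eqref{eq:strong} and Lemma~\ref{lem:hopf}, $\Theta$ is bounded below near $p$. We claim that there is $R$ such that every $z\in V$ sufficiently close to $p$ admits $z^*\in V$ with
\begin{equation}\label{eq:descent}
K(z,z^*)\leqslant R,\qquad r(z^*)\leqslant r(z)/2,\qquad\Theta(z^*)\leqslant\Theta(z)/2.
\end{equation}
This implies the lemma. Indeed, $|z^*-z|\lesssim\sqrt{r(z)}$ by \eqref{eq:I} and \eqref{eq:strong}. So, starting very near $p$, we could repeat \eqref{eq:descent} indefinitely while staying near $p$, and $\Theta$ would tend to $0$.

If the claim fails, there are $z_j\in V$ tending to $p$ for which \eqref{eq:descent} has no solution with $R=j$. Choose complex affine maps $B_j$ with $B_jF(z_j)=0$, whose linear parts $L_j$ put $I(F(z_j))$ between two fixed balls. After passing to a subsequence, $B_j\Omega\to M$, and $B_jFA_j^{-1}$ converges to a holomorphic map $G\colon\bS\to M$ with $JG(0,1)=0$.

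By Lemma~\ref{lem:lift}, there is $t_0>0$ such that
\begin{equation}\label{eq:onto}
G(w)+t_0I_M(G(w))\subset G\bigl(\{K(w,\cdot)\leqslant1\}\bigr)\qquad(w\in\bS).
\end{equation}
In particular $JG\not\equiv0$. A regular value of $G$ has at most $\deg F$ preimages. If $G(w_i)$ converged in $M$ for some sequence $w_i$ leaving every compact set, then \eqref{eq:onto} would give an open set of points with infinitely many preimages. Hence $G$ is proper.

Put $\nu_j=\nu(F(z_j))$. By \eqref{eq:kappa} and Lemma~\ref{lem:hopf}, we may assume that $r_jL_j\nu_j$ converges to a vector $e\neq0$, and we have
\begin{equation}\label{eq:e}
\kappa_M(G(w);e)\lesssim1/h(w).
\end{equation}
For $x\in M$, the points $x_j=B_j^{-1}x$ stay at bounded distance from $F(z_j)$. So $r(x_j)\asymp r_j$, and \eqref{eq:grad} gives $r(x_j+isr_j\nu_j)=r(x_j)+o(r_j)$ for each real $s$. It follows that $M+ise=M$.

By Lemma~\ref{lem:ball}, the local flow of $G^*(ie)$ near a non-critical point extends to a continuous local group of automorphisms $\gamma_s$ of $\bS$, with $G\circ\gamma_s=G+ise$. By \eqref{eq:e} and Lemma~\ref{lem:lift}, $K(w,\gamma_sw)\leqslant1$ whenever $h(w)\geqslant C|s|$. So $\gamma_s$ fixes the point at infinity. In Siegel coordinates it is therefore a Heisenberg similarity, acting on $w'$ by an affine map $w'\mapsto Tw'+b$. Its displacement is bounded on a level set of $h$. This forces $Tw'+b-w'$ to be bounded, so $T=\id$. It then forces $\Im H(w',b)$ to be bounded, so $b=0$.

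Thus the $\gamma_s$ are translations in $\Im w_n$. Consequently $\partial G/\partial w_n$ is constant, and $JG$ does not depend on $w_n$. Since $JG(0,1)=0$, we have $JG(w)=O(|w'|)$ for small $w'$. The Kobayashi unit ball about $(0,t)$ lies in $\{|w'|\lesssim\sqrt t\}$, so \eqref{eq:onto} yields
\[
\vol I_M(G(0,t))\lesssim t\,\vol I_{\bS}(0,t)\qquad(t\to0).
\]
Fix a sufficiently small $t$. By Hurwitz's theorem there are $z_j^*\in V$ with $A_jz_j^*\to(0,t)$. The ratio $\Theta(z_j^*)/\Theta(z_j)$ is unchanged by the affine maps. So for large $j$ these points satisfy \eqref{eq:descent} with $R$ independent of $j$, a contradiction.
\end{proof}

Fix $p\in S$ and put $\ell(z)=-\theta_p(z-p)$. Choose $\eps_0>0$ so small that $\{\Re\ell\leqslant2\eps_0\}\cap\partial\Omega\subset S$, and set
\[
W=\Omega\cap\{\Re\ell<2\eps_0\},\qquad W'=\Omega\cap\{\Re\ell<\eps_0\}.
\]
Then \emph{every proper self-map of $\Omega$ is locally biholomorphic on $W$.} Indeed, $V\cap\{\Re\ell\leqslant2\eps_0\}$ is compact by Lemma~\ref{lem:unbranched}. If $V$ met $W$, then $\Re\ell|_V$ would attain its minimum. So $\ell$ would be constant on a component of $V$ meeting $W$, and this component would be compact. That is impossible, since it has dimension $n-1\geqslant1$.

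\subsection{Small geodesics}

\begin{lemma}\label{lem:small}
There is a non-empty open set $\cO\subset W'\times(\C^n\setminus\{0\})$, invariant under complex scaling of the second factor, such that every geodesic with $(\varphi(0),\varphi'(0))\in\cO$ lies in $W'$.
\end{lemma}

\begin{proof}
For a geodesic $\varphi$, put $\varrho(t)=r(\varphi(\tanh t))$. We first show that, when $\varphi(\tanh t)$ is close enough to $p$,
\begin{equation}\label{eq:down}
\varrho(t+1)\leqslant e^{-1/2}\varrho(t)\quad\Longrightarrow\quad\varrho(t+2)\leqslant e^{-1/2}\varrho(t+1).
\end{equation}
Otherwise, scaling gives a geodesic $\psi$ of $\bS$ for which $g(t)=1/h(\psi(\tanh t))$ satisfies $g(1)\geqslant e^{1/2}g(0)$ and $g(2)\leqslant e^{1/2}g(1)$. The geodesics of the ball are affine slices, so $g=\alpha_1e^{2t}+\alpha_2e^{-2t}+\alpha_3$, with $\alpha_1,\alpha_2\geqslant0$ not both zero. Hence $g'-g/2$ is strictly increasing, which is incompatible with the two inequalities.

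Next, a geodesic of $\bS$ with $\psi(0)=(0,1)$ and $\psi_n'(0)=0$ has $h(\psi(\tanh1))=(\cosh 1)^{-2}<e^{-1/2}$. So if $z$ is close to $p$ and $0\ne v\in\ker\theta_z$, then all geodesics with $\varphi(0)=z$ and $\varphi'(0)\in\C v$ satisfy $\varrho(1)<e^{-1/2}\varrho(0)$. By Montel's theorem this persists on an invariant neighbourhood $\cO$ of $(z,v)$.

Now apply \eqref{eq:down} inductively. By \eqref{eq:I} and \eqref{eq:strong}, the piece $\varphi(\tanh[j,j+1])$ has diameter $\lesssim\sqrt{\varrho(j)}\leqslant e^{-j/4}\sqrt{\varrho(0)}$. So the whole ray stays as close to $p$ as we wish. The same applies to every rotation of $\varphi$.
\end{proof}

\begin{lemma}\label{lem:isometry}
(a) If $(z,v),(z,v')\in\cO$ and $\kappa(z;v)=\kappa(z;v')=\kappa(z;\frac{v+v'}2)$, then $v=v'$.

\smallskip
(b) If $F\colon\Omega\to\Omega$ is proper and holomorphic, then $\kappa(F(z);DF_zv)=\kappa(z;v)$ on $\cO$.
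\end{lemma}

\begin{proof}
(a) Normalize the common value to be $1$, and take geodesics from $z$ with initial vectors $v$ and $v'$. Their average is extremal for $\kappa$, so it is a geodesic and hence proper. The radial limits of the two geodesics lie in $S$, and their midpoints lie in $\partial\Omega$. Thus the radial limits agree almost everywhere, and the geodesics coincide.

(b) Let $\varphi$ be a geodesic tangent to $(z,v)$. If equality fails, there are $\eps>0$ and a relatively compact holomorphic disc $\psi$ in $\Omega$ with $\psi(0)=F(z)$ and $\psi'(0)=(1+\eps)(F\circ\varphi)'(0)$. Put $\psi_t=(1-t)F\circ\varphi+t\psi$ for $0\leqslant t\leqslant\frac12$. For each $\zeta$, lift the path $t\mapsto\psi_t(\zeta)$ to a path $\varphi_t(\zeta)$ starting at $\varphi(\zeta)\in W'$.

Write $r_0=r(\varphi(\zeta))$ and $m=\deg F$. Uniformly in $\zeta$ we have $r(\varphi_t(\zeta))\asymp r(\psi_t(\zeta))\asymp r_0+t$. Suppose that $\varphi_t(\zeta)\in W$ and $0\leqslant t'-t\leqslant c(r_0+t)$. Then Lemma~\ref{lem:lift}, \eqref{eq:I} and \eqref{eq:strong} give
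\[
|\varphi_{t'}(\zeta)-\varphi_t(\zeta)|\lesssim(r_0+t)^{1/2}\Bigl(\frac{t'-t}{r_0+t}\Bigr)^{1/m}\lesssim(t'-t)^{1/(2m)}.
\]
Summing over intervals of geometrically increasing length, we get $|\varphi_t(\zeta)-\varphi(\zeta)|\lesssim t^{1/(2m)}$ as long as the lift stays in $W$. So for a small $t>0$, independent of $\zeta$, it does stay in $W$.

Since $F$ is locally biholomorphic on $W$, the map $\varphi_t$ is holomorphic. It satisfies $\varphi_t(0)=z$ and $\varphi_t'(0)=(1+t\eps)\varphi'(0)$. This contradicts the extremality of $\varphi$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:rigid}}

Fix $(z_0,v_0)\in\cO$ and write $\kappa_0=\kappa(z_0;\cdot)$.

(a) The seminorms $v\mapsto\kappa(F(z_0);DF_{z_0}v)$ are at most $\kappa_0$, and they equal $\kappa_0$ on a fixed neighbourhood of $v_0$. The same holds for any limit of them. If such a limit vanished at some $u\neq0$, then $\kappa_0(v_0+tu)$ would be constant for small $t$, contrary to Lemma~\ref{lem:isometry}(a). By compactness, $\kappa(F(z_0);DF_{z_0}v)\geqslant c|v|$ with $c$ independent of $F$. Now \eqref{eq:kappa} gives $|DF_{z_0}v|\gtrsim r(F(z_0))|v|$, and (a) follows.

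(b) For a holomorphic vector field $Y$ on $W$, let $\widehat Y$ be the real vector field $(z,v)\mapsto(Y(z),DY_zv)$. Let $\mathfrak k$ be the space of those $Y$ for which $\widehat Y\kappa=0$ on $\cO$ in the sense of distributions. Equivalently, the local flow of $\widehat Y$ preserves $\kappa$ there. Automorphisms preserve $\kappa$, so by Lemma~\ref{lem:isometry}(b) the pullback of a complete field by a proper self-map belongs to $\mathfrak k$.

It remains to see that an element $Y\in\mathfrak k$ is determined by its $1$-jet at $z_0$. Suppose that its Taylor series begins with a term $Y_m\ne0$ of degree $m\geqslant2$. The field $\eps^{-m}Y(z_0+\eps x)$ preserves $\kappa(z_0+\eps x;v)$ for $v$ near $v_0$. Letting $\eps\to0$, we see that for each $x$ the linear field $v\mapsto Av$, where $A=(DY_m)_x$, preserves $\kappa_0$ near $v_0$. Multiplying $x$ by a scalar shows that the same is true of $iA$.

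So $\kappa_0(e^{\zeta A}v)$ is constant for small complex $\zeta$. Let $L$ be a complex linear form with $|L|\leqslant\kappa_0$ and $L(v)=\kappa_0(v)$. By the maximum principle $L(e^{\zeta A}v)$ is constant, so the midpoint of $v$ and $e^{\zeta A}v$ has the same norm as $v$. Lemma~\ref{lem:isometry}(a) now gives $Av=0$ for all $v$ near $v_0$. Hence $Y_m=0$, a contradiction. \qed

\section{Proof of Proposition~\ref{prop:field}}\label{sec:field}

The \emph{trace} of a holomorphic vector field $Y$ is the holomorphic vector field
\[
(\Tr Y)(z)=\sum_{f(y)=z}Df_y\,Y(y).
\]
The operator $\Tr$ is continuous for locally uniform convergence. It preserves semicompleteness: apply Lemma~\ref{lem:semi}(a) to the self-maps $z\mapsto d^{-1}\sum_{f(y)=z}f(\Phi_ty)$, where $\Phi_t$ is the flow of $Y$. In particular $\Tr\cC\subset\cC$.

Put $b(z)=r(z)+\theta_z(z)$. By convexity $\Re b\geqslant r(0)>0$, so $\chi=\overline b/b$ is a $C^1$ function on $\overline\Omega$. Define
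\[
Z_k(z)=-\sum_{f^k(y)=z}Df^k_y(y),\qquad
\widetilde Z_k(z)=-\sum_{f^k(y)=z}\chi(y)\,Df^k_y(y).
\]
The field $Z_k=\Tr^k(-z)$ is holomorphic and semicomplete, while $\widetilde Z_k$ is only continuous. Fix a closed ball $B_0\subset\Omega$ and let $N_k=\sup_{B_0}|Z_k|$. By Lemma~\ref{lem:semi}(b), $|Z_k|\lesssim N_k$ on compact sets.

We will show that $\widetilde Z_k$ is nearly holomorphic. The reason is that along any holomorphic curve $y(\zeta)$ in $\Omega$,
\begin{equation}\label{eq:chi}
|\nabla(\chi\circ y)|^2\lesssim r(y)\,\Delta(-\log r\circ y).
\end{equation}
To see this, note that the real Hessian $\mathcal H$ of $\rho$ is bounded and non-negative. Hence
\[
|\mathcal Hy'|^2+|\mathcal H(iy')|^2\lesssim\mathcal H(y',y')+\mathcal H(iy',iy')=\Delta(\rho\circ y).
\]
So the left side of \eqref{eq:chi} is $\lesssim\Delta(\rho\circ y)+|\theta_y(y')|^2$. The right side equals $\Delta(\rho\circ y)+|\theta_y(y')|^2/r(y)$.

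\subsection{Restriction to a geodesic}

Let $k\geqslant2$, and let $(\varphi,P)$ be a geodesic pair. The constants below are uniform for $\varphi(0)$ in a compact set. List the points of $f^{-k}(\varphi(\zeta))$ as $y_j(\zeta)$, $1\leqslant j\leqslant d^k$. Outside a discrete set they are locally holomorphic in $\zeta$. Put $p_j=D(P\circ f^k)_{y_j}$. By \eqref{eq:K}, Lemma~\ref{lem:hopf} and the Schwarz lemma,
\begin{equation}\label{eq:p}
r(y_j)\geqslant C^{-k}(1-|\zeta|),\qquad\|p_j\|\,r(y_j)\lesssim1-|\zeta|.
\end{equation}
In particular $M_k=\sup_{\D}\sum_j\|p_j\|$ is finite.

\begin{lemma}\label{lem:conormal}
At almost every $\zeta\in\partial\D$, all $y_j$ and $p_j$ have non-tangential limits, and these satisfy $\overline\zeta p_j=\tau_j\theta_{y_j}$ with $\tau_j\geqslant0$.
\end{lemma}

\begin{proof}
The symmetric polynomials in the pairs $(y_j,p_j)$ are bounded holomorphic functions. So is the discriminant of a general linear form on the distinct points $y_j$, and it is not identically zero. At almost every point of the circle these functions have non-tangential limits, and the limit of the discriminant is non-zero. In every sufficiently truncated Stolz angle at such a point, the $y_j$ and $p_j$ are single-valued and have limits.

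Assume that the point is $\zeta=1$. Denote the limits for one branch by $y^*\in\partial\Omega$ and $p^*$. Take $u$ with $\Re\theta_{y^*}(u)<0$, and set
\[
g_\eps(s,t)=\eps^{-1}\Bigl(1-P\circ f^k\bigl(y_j(1-\eps s)+\eps tu\bigr)\Bigr).
\]
By \eqref{eq:p}, there is $\delta>0$, depending on $k$ and $u$, such that for small $\eps$ these functions are defined on any given compact subset of the domain
\[
\{(s,t):\ \Re s>0,\text{ and either }|t|<\delta\Re s\text{ or }|\arg t|<\delta\}.
\]
They have positive real part, and $g_\eps(s,0)=s$. So they have a limit point $g$, with $g(s,0)=s$ and $\partial_tg(s,0)=-p^*(u)$.

For $t\geqslant0$, the map $g(\cdot,t)$ sends the right half-plane into itself. Differentiating the inequality $|\partial_sg|\,\Re s\leqslant\Re g$ at $t=0$ gives $\Re p^*(u)\leqslant0$. This holds whenever $\Re\theta_{y^*}(u)<0$, so $p^*$ is a non-negative multiple of $\theta_{y^*}$.
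\end{proof}

Consider the bounded functions
\[
A_k=DP(Z_k\circ\varphi)=-\sum_jp_j(y_j),\qquad
\widetilde A_k=DP(\widetilde Z_k\circ\varphi)=-\sum_j\chi(y_j)p_j(y_j).
\]
By Lemma~\ref{lem:conormal}, $A_k/\zeta=-\sum\tau_jb(y_j)$ almost everywhere on the circle. Hence, almost everywhere on the circle,
\begin{equation}\label{eq:circle}
\widetilde A_k=\zeta^2\,\overline{A_k},\qquad|A_k|\lesssim\sum_j\|p_j\|\lesssim-\Re(A_k/\zeta).
\end{equation}

\begin{lemma}\label{lem:quadratic}
Put $E_k=(kd^kM_k)^{1/2}$. Then $\int_\D|\overline\partial\widetilde A_k|\lesssim E_k$, and $A_k$ differs from its Taylor polynomial of degree two by $O(E_k)$, uniformly on $\D$. Moreover $M_k\lesssim N_k+kd^k$.
\end{lemma}

\begin{proof}
Put $\omega_j=\Delta(-\log r\circ y_j)$ and $u=\sum_j\|p_j\|\,r(y_j)^{-1/k}$. Since $\log\|p_j\|$ is subharmonic and $r\leqslant1$, the function $u$ is subharmonic, with $\Delta u\geqslant k^{-1}\sum\|p_j\|\omega_j$. By \eqref{eq:chi}, the Cauchy--Schwarz inequality and \eqref{eq:p},
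\begin{equation}\label{eq:dbar}
|\overline\partial\widetilde A_k|^2\lesssim\Bigl(\sum_j\|p_j\|r(y_j)\Bigr)\Bigl(\sum_j\|p_j\|\omega_j\Bigr)\lesssim kd^k(1-|\zeta|)\,\Delta u.
\end{equation}
The discrete exceptional set is removable here, because $u$ and $\widetilde A_k$ are continuous.

By \eqref{eq:p} we have $u\lesssim M_k(1-|\zeta|)^{-1/2}$. On a disc of radius $t/4$ whose centre is at distance $t$ from the circle, the mass of $\Delta u$ is therefore $\lesssim M_kt^{-1/2}$. By \eqref{eq:dbar}, the integral of $|\overline\partial\widetilde A_k|$ over this disc is $\lesssim E_kt^{5/4}$. Summing over a Whitney covering of $\D$ gives, uniformly for $\zeta\in\D$,
\begin{equation}\label{eq:whitney}
\int_\D\frac{|\overline\partial\widetilde A_k(\xi)|}{|1-\overline\zeta\xi|}\ \lesssim\ E_k\sum_{t=2^{-l}}t^{1/4}\log\frac2t\ \lesssim\ E_k.
\end{equation}

Write $A_k=\sum\alpha_m\zeta^m$. By \eqref{eq:circle} and Stokes' theorem, $\overline{\alpha_m}=\pi^{-1}\int_\D\xi^{m-3}\,\overline\partial\widetilde A_k$ for $m\geqslant3$. So $|\sum_{m\geqslant3}\alpha_m\zeta^m|$ is bounded by the integral in \eqref{eq:whitney}.

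Finally, $\alpha_0,\alpha_1,\alpha_2$ are $O(N_k)$, by Cauchy's estimates on $|\zeta|\leqslant\frac12$. The function $\sum\|p_j\|$ is bounded and subharmonic, so \eqref{eq:circle} gives
\[
M_k\lesssim\sup|A_k|\lesssim N_k+(kd^kM_k)^{1/2}.
\]
The last assertion follows.
\end{proof}

Every tangent vector at $z$ is normed by a form $DP_z$ coming from a geodesic pair with $\varphi(0)=z$. So we can choose $n$ such forms that are uniformly linearly independent. Lemma~\ref{lem:quadratic} then gives, on compact sets,
\begin{equation}\label{eq:sum}
\sum_{f^k(y)=z}\|Df^k_y\|\lesssim N_k+kd^k.
\end{equation}
On the other hand, the integral of $\sum_{f^k(y)=z}|Jf^k(y)|^{-2}$ over $z\in B_0$ is at most $\vol\Omega$. Choose $z\in B_0$ at which this sum is $O(1)$. By Jensen's inequality, $\sum|Jf^k(y)|^{1/n}\gtrsim d^{k+k/(2n)}$ at this point. Comparing with \eqref{eq:sum}, we conclude that for large $k$
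\begin{equation}\label{eq:N}
N_k\gtrsim d^{k+k/(2n)},\qquad M_k\lesssim N_k,\qquad E_k=o(N_k).
\end{equation}

\subsection{Passing to the limit}

\begin{claim}\label{claim:limit}
Every subsequence of $\widetilde Z_k/N_k$ has a further subsequence which converges locally uniformly to a holomorphic vector field.
\end{claim}

\begin{proof}
The sequence is locally bounded, by \eqref{eq:sum}. Let $\psi$ be an affine disc which maps $\{|\zeta|\leqslant3\}$ into a given compact subset of $\Omega$, and put $U=\widetilde Z_k\circ\psi$. Repeat the proof of \eqref{eq:dbar} with $\psi$ in place of $\varphi$ and $Df^k_{y_j}$ in place of $p_j$. This gives $|\overline\partial U|^2\lesssim kd^k\Delta u$, where $u$ is subharmonic and $0\leqslant u\lesssim N_k$. By Jensen's formula, $\int_\D\log(2/|\zeta|)\,\Delta u\lesssim N_k$.

Put $\delta=\exp(-k^2d^k)$. The Cauchy--Schwarz inequality and \eqref{eq:N} give
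\[
\int_\D|\overline\partial U|+\int_{\delta<|\zeta|<1}\frac{|\overline\partial U|}{|\zeta|}\ \lesssim\ \bigl(kd^kN_k\log\log(2/\delta)\bigr)^{1/2}=o(N_k).
\]
So $\oint_{|\zeta|=1}U\,d\zeta=o(N_k)$, and the means of $U$ over $|\zeta|=1$ and over $|\zeta|=\delta$ differ by $o(N_k)$.

By Lemma~\ref{lem:lift} with $m=d^k$, the fibre over $\psi(\zeta)$ for $|\zeta|\leqslant\delta$ can be matched with the fibre over $\psi(0)$, with multiplicities, within distance $O(d^ke^{-k^2})$. Near these fibres $r\geqslant C^{-k}$, so $y\mapsto\chi(y)Df^k_y(y)$ has Lipschitz constant at most $C^k$. Thus $U(\zeta)-U(0)=o(1)$ for $|\zeta|\leqslant\delta$.

It follows that $\widetilde Z_k/N_k$ differs from its circular means by $o(1)$, uniformly on compact sets. It therefore differs by $o(1)$ from its convolution with a fixed radial bump function. These convolutions are equicontinuous, which gives a convergent subsequence. The limit is holomorphic on each complex line by Morera's theorem, and hence holomorphic.
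\end{proof}

\begin{claim}\label{claim:span}
Every limit point $Z$ of $Z_k/N_k$ lies in the complex span of $\cC$.
\end{claim}

\begin{proof}
Passing to a subsequence, assume also that $\widetilde Z_k/N_k\to\widetilde Z$. Fix a geodesic pair, and put $A=DP(Z\circ\varphi)$ and $\widetilde A=DP(\widetilde Z\circ\varphi)$. By Lemma~\ref{lem:quadratic} and \eqref{eq:N}, $A$ is a polynomial of degree at most two, and $A_k/N_k\to A$ uniformly on $\D$.

For fixed $m$, the integrals of $\widetilde A_k\zeta^{-m-1}d\zeta$ over the circles of radii $\frac12$ and $1$ differ by $O(E_k)$. Hence \eqref{eq:circle} shows that $\widetilde A$ is also a polynomial of degree at most two, and that on the circle
\[
\widetilde A/\zeta=\overline{A/\zeta},\qquad|\Im(A/\zeta)|\leqslant-C\Re(A/\zeta).
\]
Here $C$ depends only on $\Omega$.

Put $X_1=(Z+\widetilde Z)/2$ and $X_2=(Z-\widetilde Z)/(2i)$. For $Y=X_1$ and for $Y=CX_1+X_2$, the function $DP(Y\circ\varphi)/\zeta$ is real and non-positive on the circle. So the polynomial field $DP(Y\circ\varphi)$ and its multiples by $\pm i$ are semicomplete on $\D$. This holds for every geodesic pair, so both fields lie in $\cC$ by Lemma~\ref{lem:semi}(a). Finally, $Z=X_1+iX_2$.
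\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:field}}

By H.~Cartan's theorem, the complete holomorphic vector fields on $\Omega$ form a finite-dimensional real Lie algebra $\mathfrak g$. By Liouville's theorem, $\mathfrak g\cap i\mathfrak g=0$. So $\cC\subset i\mathfrak g$ is a closed convex cone containing no line. It is non-zero by Claim~\ref{claim:span}. Let $\mathfrak h$ be its complex span, normed by the supremum on $B_0$, and let $\Lambda$ be the spectral radius of $\Tr$ on $\mathfrak h$. By the Perron--Frobenius theorem for cones \cite{Bi}, there is a non-zero $X\in\cC$ with $\Tr X=\Lambda X$. Put $\lambda=\Lambda/d$.

Since $Z_{k+m}=\Tr^mZ_k$, Claim~\ref{claim:span} gives
\[
\limsup_{k\to\infty}N_{k+m}/N_k\leqslant\|\Tr^m|_{\mathfrak h}\|\qquad\text{for each }m.
\]
Hence $\limsup N_k^{1/k}\leqslant\Lambda$. Together with \eqref{eq:N}, this proves part (b) and shows that $\lambda>1$.

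Let $\mathfrak m$ be the real span of the meromorphic vector fields $(f^k)^*Y$, for $k\geqslant0$ and $Y\in\mathfrak g$. It is finite-dimensional by Proposition~\ref{prop:rigid}(b). The map $f^*\colon\mathfrak m\to\mathfrak m$ is injective, and hence bijective. The trace makes sense for meromorphic fields, and $\Tr f^*Y=d\cdot Y$. So $\Tr=d\,(f^*)^{-1}$ on $\mathfrak m$. Applying this to $iX\in\mathfrak m$ gives $f^*X=\lambda^{-1}X$, which is part (a). \qed

\section{Proof of Proposition~\ref{prop:normal}}\label{sec:normal}

Put $\sigma=1-\tanh K(0,\cdot)$, so that $\sigma\asymp r$. If $(\varphi,P)$ is a geodesic pair with $\varphi(0)=0$, then $\sigma\leqslant1-|P|$, with equality on $\varphi(\D)$. Hence, along a smooth curve $z(t)$,
\begin{equation}\label{eq:sigma}
\Bigl|\frac{d}{dt}\sigma(z(t))\Bigr|\leqslant|DP(z'(t))|
\end{equation}
whenever the derivative exists and $z(t)\in\varphi(\D)\setminus\{0\}$.

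By Lemma~\ref{lem:semi}(a), $iDP(X\circ\varphi)$ is a complete field on $\D$, so it is a polynomial of degree at most two. When $\varphi(0)=0$ its coefficients are uniformly bounded. By \eqref{eq:sigma}, $\sigma$ changes at a bounded rate along the trajectories of $\alpha X$, $|\alpha|=1$. So the complex flow $\Phi_\tau(z)$ of $X$ exists for $|\tau|<c\,r(z)$, and
\begin{equation}\label{eq:X}
\kappa(z;X(z))\lesssim1/r(z).
\end{equation}

\subsection{Key lemma}

We gain a power of $r$ in the normal derivative of $X$, using the fact that translation in the direction $i\nu$ is almost an isometry.

\begin{lemma}\label{lem:derivative}
For $z=q+t\nu(q)$ with $t$ small, $\kappa(z;DX_z\,\nu(q))\lesssim t^{-2+1/20}$.
\end{lemma}

\begin{proof}
Write $\nu=\nu(q)$, $\eta=t^{1/10}$ and $z_s=z+st\nu$. Let $x$ be within Kobayashi distance $\frac12\log(1/\eta)+O(1)$ of some $z_{s_0}$, with $s_0$ imaginary and $|s_0|\leqslant1/\eta$. By \eqref{eq:K} and \eqref{eq:grad}, $r(x)\gtrsim\eta t$ and $\|\theta_x-\theta_q\|\lesssim(t/\eta)^{1/2}$. Therefore
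\begin{equation}\label{eq:translate}
r(x+st\nu)=r(x)+t\Re s+o(\eta t)\qquad(s\in\C,\ |s|\leqslant1/\eta).
\end{equation}

Take a geodesic pair with $\varphi(0)=z$. For $|\zeta|\leqslant\frac12$ and $s$ in the half-disc $\Pi=\{\Re s\geqslant0,\ |s|\leqslant1/\eta\}$, put
\[
A_s(\zeta)=t\,DP_{\varphi(\zeta)}\bigl(X(\varphi(\zeta)+st\nu)\bigr).
\]
These functions are uniformly bounded. Indeed, let $x=\varphi(\zeta)$ and $\eps=c/(1+\Re s)$. Then $x-\eps st\nu\in\Omega$ by \eqref{eq:translate}, so $I(x)\supset\frac\eps2I(x+st\nu)$ by convexity. Since $r(x+st\nu)\asymp t(1+\Re s)$, the bound follows from \eqref{eq:X}.

Now let $s\in\Pi$ be imaginary, and set
\[
g(\zeta,\tau)=P\bigl(\Phi_{it\tau}(\varphi(\zeta)+st\nu)-st\nu\bigr).
\]
By \eqref{eq:translate}, $\varphi+st\nu$ maps $\{|\zeta|<1-\eta/2\}$ into $\Omega$. So it maps $\{|\zeta|\leqslant1-\eta\}$ within distance $\frac12\log(1/\eta)+O(1)$ of $z_s$. For real $|\tau|\leqslant c$, the isometry $\Phi_{it\tau}$ moves $z_s$ by at most $1$. Using \eqref{eq:translate} again, we see that $g$ is defined for these $\tau$ and for $|\zeta|\leqslant1-\eta$. In the same way it is defined for complex $|\tau|\leqslant c$ and $|\zeta|\leqslant\frac12$. There $g=\zeta+i\tau A_s(\zeta)+O(\tau^2)$.

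Take $\tau=\pm\sqrt\eta$. The self-map $\zeta\mapsto g((1-\eta)\zeta,\tau)$ of $\D$ has Taylor coefficients
\[
b_0=i\tau A_s(0)+O(\eta),\quad b_1=1+i\tau A_s'(0)+O(\eta),\quad b_2=\tfrac i2\tau A_s''(0)+O(\eta).
\]
Since $|b_1|\leqslant1$ for both signs of $\tau$, we have $|b_1|^2=1+O(\eta)$. Schur's inequality
\[
\bigl|b_2(1-|b_0|^2)+\overline{b_0}\,b_1^2\bigr|\leqslant(1-|b_0|^2)^2-|b_1|^2
\]
then gives $b_2+\overline{b_0}=O(\eta)$.

Thus the bounded holomorphic functions $g_1(s)=A_s(0)$ and $g_2(s)=\frac12A_s''(0)$ satisfy $g_1=\overline{g_2}+O(\sqrt\eta)$ on the diameter of $\Pi$. Write Cauchy's formula for $g_1'(1)$ on $\partial\Pi$. Add to it the integral of $\overline{g_2(-\overline s)}/(s-1)^2$ around the opposite half-disc, which is zero. The diameter contributes $O(\sqrt\eta)$ and the two arcs contribute $O(\eta)$. Hence
\[
t^2\,\bigl|DP_z(DX_{z+t\nu}\,\nu)\bigr|=|g_1'(1)|\lesssim t^{1/20}.
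\]
The geodesic pair was arbitrary, and $K(z,z+t\nu)$ is bounded. So this proves the lemma at the point $q+2t\nu$.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:normal}}

Put $\gamma=1/20$. By Lemma~\ref{lem:derivative}, \eqref{eq:kappa} and the bound $\|\theta_z-\theta_q\|\lesssim t$, we have $|\theta_q(DX_z\nu)|\lesssim t^{\gamma-1}$. So there is a number $a(q)\in\C$ with
\[
-\theta_q\bigl(X(q+t\nu(q))\bigr)=a(q)+O(t^\gamma).
\]
Since $|X|\lesssim1/r$ and $\|DX\|\lesssim1/r^2$, it follows that $|a(q)-a(q')|\lesssim t^\gamma+|q-q'|t^{-2}$ when $|q-q'|\leqslant ct$. Taking $t=|q-q'|^{1/3}$ shows that $a$ is H\"older continuous.

Let $z=q+t\nu$ and $s=t^{1/4}$. By convexity, $I(z)\supset(t/u)I(q+u\nu)$ for $u\geqslant t$. Hence
\[
\kappa\bigl(z;X(z)-X(q+s\nu)\bigr)\lesssim\int_t^s\frac ut\,u^{\gamma-2}\,du\lesssim\frac{s^\gamma}t.
\]
The vector $v=X(q+s\nu)-a(q)\nu$ satisfies $|v|\lesssim1/s$ and $|\theta_z(v)|\lesssim s^\gamma+t/s$. So \eqref{eq:kappa} gives $\kappa(z;v)\lesssim s^\gamma/t$ as well. This is the required estimate, with $\beta=\gamma/4$. In particular,
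\begin{equation}\label{eq:speed}
|X(z)|\lesssim r(z)^{\beta-1},\qquad-\theta_z(X(z))=a(q)+O(|z-q|^\beta)
\end{equation}
for all $z\in\Omega$ and $q\in\partial\Omega$.

Suppose that $\Re(\alpha a(q))<0$ for some $\alpha\in\{1,i,-i\}$. Near $q$, the function $r$ decreases at a definite rate along the flow of $\alpha X$. By \eqref{eq:speed}, a trajectory starting at a point $z$ very close to $q$ has length $\lesssim r(z)^\beta$. So it stays near $q$ and reaches $\partial\Omega$ in finite time. This contradicts semicompleteness. Hence $a\geqslant0$.

Finally, suppose that $a\equiv0$. For every geodesic pair, $|DP(X(\varphi(\zeta)))|\lesssim(1-|\zeta|)^\beta$, so $DP(X\circ\varphi)=0$. This forces $X=0$, contrary to our assumption. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

A proper map of degree one is an automorphism, so assume that $f$ has degree $d\geqslant2$. Write $\Omega_\delta=\{r\geqslant\delta\}$.

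\subsection{Fibres away from the boundary}

\begin{lemma}\label{lem:count}
There is a constant $C_0$ such that the following hold for all $k\geqslant1$, all $L\geqslant1$ and all small $\delta>0$.

\smallskip
(a) The set $\{x\in\Omega_\delta:\ |Jf^k(x)|<e^{-L}\}$ has volume at most $C_0\exp(-\delta^{C_0}L/k)$.

\smallskip
(b) A fibre of $f^k$ contains at most $\delta^{-C_0}L^n$ points $x\in\Omega_\delta$ with $|Jf^k(x)|\geqslant e^{-L}$.
\end{lemma}

\begin{proof}
(a) By Cauchy's estimates, the plurisubharmonic function $\psi=\log|Jf^k|-n\log(C/\delta)$ is negative on $\Omega_{\delta/2}$. By Proposition~\ref{prop:rigid}(a) and Lemma~\ref{lem:hopf}, $\psi(z_0)\geqslant-Ck\log(1/\delta)$.

Let $x\in\Omega_\delta$. Since $r$ is concave, the ball with centre $x+t(z_0-x)$ and radius $c(\delta+t)$ lies in $\Omega_{\delta/2}$ for $0\leqslant t\leqslant1$. Apply the sub-mean value inequality along a chain of $O(\log(1/\delta))$ overlapping balls of this kind. It shows that the mean of $|\psi|$ over $B(x,c\delta)$ is at most $k\delta^{-C}$. By the exponential integrability of plurisubharmonic functions \cite[Section~4.4]{Ho}, after enlarging $C$, the mean of $\exp(\delta^C|\psi|/k)$ over a smaller ball $B(x,c'\delta)$ is bounded. Cover $\Omega_\delta$ by such balls with bounded overlap, and apply Chebyshev's inequality.

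(b) Cover $\Omega_\delta$ by $O(\delta^{-2n})$ balls of radius $c\delta$ whose fourfold enlargements lie in $\Omega$. After rescaling, it suffices to prove the following: if $G\colon\B\to\B$ is holomorphic and $L'\geqslant1$, then $G$ has $O(L'^n)$ zeros in $\frac14\B$ at which $|JG|\geqslant e^{-L'}$. We apply this with $L'=L+O(\log(1/\delta))$.

The balls of radius $ce^{-L'}$ about these zeros are disjoint, and $|G|\gtrsim e^{-2L'}$ on their boundaries. The Taylor polynomial of $G$ of degree $m$ approximates $G$ within $2^{1-m}$ on $\frac12\B$. Take $m=\lceil CL'\rceil$. By Rouch\'e's theorem this polynomial map has a zero in each of the balls. These zeros are isolated, because there are none on the boundary spheres. By B\'ezout's theorem there are at most $m^n$ of them.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

Let $X$ and $\lambda$ be as in Proposition~\ref{prop:field}, and let $a$ and $\beta$ be as in Proposition~\ref{prop:normal}. The flow $\Phi_s$ of $X$, $s\geqslant0$, consists of injective self-maps of $\Omega$, and
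\begin{equation}\label{eq:equivariant}
f^k\circ\Phi_s=\Phi_{\lambda^ks}\circ f^k.
\end{equation}
Fix a small $\eps>0$, let $k$ be large, and put $\eta=e^{-2\eps k}$. The constants below do not depend on $\eps$.

\smallskip
\emph{A set of targets.} Put $t_k=e^{-C_1k}$, where $C_1$ is a large constant. Let $q$ range over a non-empty open subset of $\partial\Omega$ on which $a$ is bounded below by a positive constant. The function $t\mapsto\sigma(q+t\nu(q))$ is comparable to $t$. It is uniformly Lipschitz, by \eqref{eq:sigma} and the Schwarz lemma. So its derivative is at least $c$ on a subset of $[t_k,Ct_k]$ of measure at least $ct_k$.

Let $G_k$ be the set of the corresponding points $z=q+t\nu(q)$ which are regular values of $f^k$. Then $\vol G_k\gtrsim t_k$. For $z\in G_k$, take a geodesic pair with $\varphi(0)=0$ passing through $z$. By \eqref{eq:sigma}, $|DP_z(\nu(q))|\geqslant c$. So Proposition~\ref{prop:normal} gives $|DP_z(X(z))|\gtrsim1$.

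\smallskip
\emph{Half of each fibre has large normal speed.} Let $z\in G_k$ and $f^k(y)=z$. Then $C^{-k}t_k\leqslant r(y)\leqslant C^kt_k\leqslant e^{-k}$. Write $y=q_y+t_y\nu(q_y)$ and $p_y=D(P\circ f^k)_y$. By Proposition~\ref{prop:field}(a), $|p_y(X(y))|\gtrsim\lambda^k$. On the other hand, if $C_1$ is large enough, the Schwarz lemma and Proposition~\ref{prop:normal} give
\[
\bigl|p_y\bigl(X(y)-a(q_y)\nu(q_y)\bigr)\bigr|\lesssim r(z)\,r(y)^{\beta-1}\leqslant C^kr(y)^\beta=o(1).
\]
Thus $a(q_y)\|p_y\|\gtrsim\lambda^k$. By Proposition~\ref{prop:field}(b), at least half of the $d^k$ points $y$ satisfy $\|p_y\|\leqslant2C_\eps\lambda^ke^{\eps k}$. So at least half of them belong to
\[
Y_k=\{y\in f^{-k}(G_k):\ a(q_y)\geqslant\eta\}.
\]

\smallskip
\emph{Moving inwards.} Let $y\in Y_k$. By \eqref{eq:speed}, $\frac d{ds}r(\Phi_sy)\geqslant\eta/2$ as long as $|\Phi_sy-q_y|\leqslant c\eta^{1/\beta}$. During this time,
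\[
|\Phi_sy-q_y|\lesssim e^{-k}+\int_0^s(\eta u)^{\beta-1}\,du\lesssim e^{-k}+\eta^{\beta-1}s^\beta.
\]
Put $T=\eta^{C_2}$, where $C_2$ is large in terms of $\beta$. Provided that $\eps<\beta/4$, it follows that
\[
r(\Phi_sy)\geqslant r(y)+\eta s/2\qquad(0\leqslant s\leqslant T).
\]
In particular $\Phi_T(Y_k)\subset\Omega_\delta$, where $\delta=\eta T/2$.

By \eqref{eq:X}, \eqref{eq:I} and Cauchy's estimates on $x+\frac12I(x)$, the operator $DX_x$ has norm $\lesssim1/r(x)$ with respect to $\|\cdot\|_x$. The same bound holds for its trace. Liouville's formula therefore gives
\begin{equation}\label{eq:jacflow}
|J\Phi_T(y)|\geqslant\exp\Bigl(-C\int_0^T\frac{ds}{r(y)+\eta s/2}\Bigr)\geqslant e^{-Ck/\eta}\qquad(y\in Y_k).
\end{equation}

\smallskip
\emph{Counting.} Put $L=k^3\eta^{-1}\delta^{-C_0}$, and let $Y_k'$ be the set of $y\in Y_k$ with $|Jf^k(\Phi_Ty)|<e^{-L}$. By Cauchy's estimates, $|Jf^k|\leqslant e^{Ck}$ on $Y_k$. So Lemma~\ref{lem:count}(a) and \eqref{eq:jacflow} give
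\[
\vol f^k(Y_k')\leqslant e^{Ck}\cdot e^{Ck/\eta}\cdot C_0e^{-k^2/\eta}<\vol G_k
\]
for large $k$. Choose $z\in G_k\setminus f^k(Y_k')$, and consider the points $\Phi_T(y)$ for $y\in Y_k\cap f^{-k}(z)$. There are at least $d^k/2$ of them. They lie in $\Omega_\delta$, and $|Jf^k|\geqslant e^{-L}$ at each of them. By \eqref{eq:equivariant}, they all belong to the fibre of $f^k$ over $\Phi_{\lambda^kT}(z)$. Lemma~\ref{lem:count}(b) now yields
\[
d^k/2\leqslant\delta^{-C_0}L^n\leqslant Ck^{3n}e^{C\eps k}.
\]
Since $C$ does not depend on $\eps$, we may assume that $C\eps<\log d$. The inequality then fails for large $k$. This contradiction shows that $d=1$, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
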